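\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\F{\mathbf{F}}
\def\C{\mathbf{C}}
\def\cO{\mathcal{O}}
\def\cA{\mathcal{A}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cP{\mathcal{P}}
\def\cQ{\mathcal{Q}}
\def\p{\mathfrak{p}}
\def\fr{\mathfrak{r}}
\def\fa{\mathfrak{a}}
\def\bmu{\boldsymbol{\mu}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\odd}{odd}
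\DeclareMathOperator{\Nm}{Nm}

\title[Quadratic twists and Hilbert's tenth problem]{Bounded ranks of quadratic twists and Hilbert's tenth problem over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11G05, 11U05, Secondary: 11G10, 14G05}

\begin{document}

\begin{abstract}
We prove that at least one of two open problems has an affirmative answer. Either Hilbert's tenth problem is undecidable over every number field, or every elliptic curve over $\mathbf{Q}$ has quadratic twists of arbitrarily large Mordell--Weil rank. More precisely, a bound for the ranks in a single family of quadratic twists over $\mathbf{Q}$ implies that $\mathbf{Z}$ is Diophantine in every number field. The main step is unconditional: in every number field, the set of rational multiples of squares is Diophantine.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

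Two old conjectures describe the ranks of the quadratic twists $E^{(d)}$ of an elliptic curve $E/\Q$. Goldfeld \cite{goldfeld} predicted that the rank is almost always $0$ or $1$, and Honda \cite{honda} predicted that it is bounded. The first prediction has been confirmed by Smith \cite{smith} (see \cite{oaig} for analytic ranks). Its expected form over a general number field was found by Klagsbrun, Mazur and Rubin \cite{kmr}. The second is open for every $E$. It is supported by the heuristics of \cite{watkins} and \cite{ppvw}, although its analogue over function fields is false \cite{ts}.

The twisting method of \cite{kmr} grew out of the work of Mazur and Rubin \cite{mr} on Hilbert's tenth problem over rings of integers. That problem was settled by Koymans and Pagano \cite{kp} and by Alp\"oge, Bhargava, Ho and Shnidman \cite{abhs}. For the fields themselves, progress is very recent. OpenAI \cite{oaih} proposed a proof of undecidability over $\Q$. Bhargava and Burungale then showed that $\Z$ is Diophantine in $\Q$ \cite{bb1} and in every totally real field \cite{bb2}. For fields with a complex place, the results we know of assume the $abc$ conjecture over the field in question \cite{pv,bb2}.

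Our main theorem ties the remaining cases to Honda's conjecture.

\begin{introthm}
\label{thma}
At least one of the following is true.
\begin{enumerate}
\item For every number field $K$, both $\Q$ and $\Z$ are Diophantine in $K$, and Hilbert's tenth problem over $K$ is undecidable.
\item For every elliptic curve $E/\Q$, the rank of $E^{(d)}(\Q)$ is unbounded as $d$ runs through $\Q^\times$.
\end{enumerate}
\end{introthm}

For example, if the curves $y^2=x^3-d^2x$ have bounded rank over $\Q$, then Hilbert's tenth problem is undecidable over all number fields at once. The same conclusion follows from the boundedness of ranks over $\Q$ predicted in \cite{ppvw}. In the other direction, an algorithm for solving equations over $\Q(i)$ would force every twist family over $\Q$ to contain curves of arbitrarily large rank. We know no implication between boundedness of ranks and the $abc$ conjecture.

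We have not been able to prove (i) outright, and we do not determine which alternative holds. The following part of the argument needs no hypothesis.

\begin{introthm}
\label{thmb}
For every number field $K$, the group $\Q^\times K^{\times2}$ is Diophantine in $K$.
\end{introthm}

The proofs in \cite{pv,bb2} bound the \emph{height} of an unwanted solution. We use no height inequality over $K$. Instead we show that unwanted solutions multiply. Suppose $K/\Q$ is Galois and $g\in\Q[T]$. If $t$ is irrational and $g(t)\in\Q^\times K^{\times2}$, then $t$ and its conjugates lie on the same twist of the curve $y^2=g(T)$. If $\Q$ is not Diophantine in $K$, then every Diophantine condition that holds for all rational parameters also holds for an irrational one. Using Theorem \ref{thmb}, we apply this repeatedly and double the number of points on a single twist each time. The quantitative Mordell--Lang theorem of R\'emond \cite{remond} then converts many points over $K$ into large rank over $\Q$.

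We use two results from recent preprints on definability, stated in Theorem \ref{inputs}, and Kai's theorem \cite{kai} on prime values of linear forms. Several ideas are also borrowed. The rank stability theorem of \S\ref{stable} extends the argument of \cite{abhs} from quadratic to cyclic extensions, changing local conditions one prime at a time as in \cite{mr,kmr}. Approximation through formal groups (\S\ref{approx}) follows Poonen \cite{poonen} and Mazur, Rubin and Shlapentokh \cite{mrs}. Predicates that exclude poles of odd order were introduced by Pheidas \cite{pheidas}. Their use to carry an odd valuation from one prime to its conjugates is due to Pasten and Vidaux \cite{pv}.

Here is an outline. In \S\ref{stable} we construct abelian varieties whose rank is positive and does not grow in a given cyclic extension. In \S\ref{approx} and \S\ref{oddsec} we derive two Diophantine tools, one for approximation and one for testing congruences. These are combined with Hilbert reciprocity in \S\ref{classes} to prove Theorem \ref{thmb}. The doubling argument is in \S\ref{doubling}, the count of points on twists is in \S\ref{count}, and Theorem \ref{thma} is proved in \S\ref{final}.

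\section{Notation}
\label{notation}

Let $K$ be a number field. A subset of $K^r$ is \emph{Diophantine} if it is a projection of the set of $K$-solutions of a system of polynomial equations over $K$. Diophantine sets are closed under finite unions, finite intersections, projections and automorphisms of $K$. The sets $K^\times$ and $\{x:v(x)\ge0\}$, for a prime $v$, are Diophantine, and so is the set of totally positive elements (see \cite{shlap}). If $K'/K$ is finite, a basis identifies Diophantine sets over $K'$ with Diophantine sets over $K$. In particular, if $Y$ is Diophantine in $K'$, then $Y\cap K$ is Diophantine in $K$.

\begin{thm}
\label{inputs}
\hfill
\begin{enumerate}
\item $\Z$ is Diophantine in $\Q$.
\item For every number field $K$ there are a Diophantine set $\Phi_0\subset K$ containing $\Z$ and a finite set of primes, outside of which no element of $\Phi_0$ has negative odd valuation.
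\end{enumerate}
\end{thm}

\begin{proof}
For (i) see \cite[Theorem A]{bb1}. Assertion (ii) is deduced from work of Burungale in \cite[\S3]{pv}. See also \cite[\S1.3]{bb2}.
\end{proof}

Except in \S\ref{stable} and \S\ref{count}, $L$ denotes a finite Galois extension of $\Q$ with group $G$, and $\omega_1,\dots,\omega_n$ is a $\Z$-basis of $\cO_L$. Fix a finite set $S$ of rational primes such that
\begin{itemize}
\item $S$ contains $2$, the primes that ramify in $L$, and the primes below the exceptional set of Theorem \ref{inputs}(ii) for $L$,
\item the narrow class group of every subfield of $L$ is generated by primes above $S$.
\end{itemize}
Put $N:=4\prod_{p\in S}p$. For $x\in L^\times$, let $\odd(x)$ be the set of primes $v\nmid N$ of $L$ such that $v(x)$ is odd.

\section{Twists with stable rank}
\label{stable}

In this section $F'/F$ is a cyclic extension of number fields of prime power degree $e$, with Galois group $\Delta$. We fix a prime $\ell\ge5$ not dividing $e$. We assume that $\bmu_\ell\subset F$, and that $\ell$ and $-1$ generate $(\Z/e\Z)^\times$. Our goal is the following.

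\begin{thm}
\label{stablethm}
There is an abelian variety $A/F$ with $0<\rk A(F)=\rk A(F')$.
\end{thm}

\begin{defn}
For $\delta\in F^\times$ let $J_\delta$ be the Jacobian of the curve
$$
\delta y^\ell=x(1-x).
$$
It is the twist of $J_1$ by the Kummer character of $\delta$. A generator $\zeta$ of $\bmu_\ell$ acts on it, and $\lambda:=1-\zeta$ is an isogeny of degree $\ell$. The kernel of $\lambda$ is generated by the class of $(0,0)-\infty$. We identify it with $\bmu_\ell$ by sending this class to $\zeta$.

For a place $v$ of $F$ put $H_v:=\prod_{w\mid v}(F'_w)^\times/(F'_w)^{\times\ell}$. Let $U_v\subset H_v$ be the image of the units, and let $W_v(\delta)\subset H_v$ be the Kummer image of $\prod_{w\mid v}J_\delta(F'_w)/\lambda$. The group $W_v(\delta)$ depends only on the class of $\delta$ in $F_v^\times/F_v^{\times\ell}$. Define
$$
\Sel(\delta):=\{c\in (F')^\times/(F')^{\times\ell}:\text{$c_v\in W_v(\delta)$ for every $v$}\}.
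$$
This is a finite $\F_\ell[\Delta]$-module containing $J_\delta(F')/\lambda J_\delta(F')$.
\end{defn}

Let $k:=\F_\ell(\bmu_e)$. If $V$ is an $\F_\ell[\Delta]$-module and $\chi:\Delta\to k^\times$ is a character, $V^\chi$ denotes the $\chi$-eigenspace of $V\otimes k$. The Hilbert symbol pairs $H_v^\chi$ perfectly with $H_v^{\chi^{-1}}$. We write $\Delta_v$ for the decomposition group at $v$.

\begin{lem}
\label{local}
\hfill
\begin{enumerate}
\item $W_v(\delta)$ is its own annihilator under the Hilbert symbol.
\item Suppose $v\nmid\ell\infty$. If $\ell\mid v(\delta)$ then $W_v(\delta)=U_v$. Otherwise $W_v(\delta)\cap U_v=0$.
\item Suppose $v\nmid\ell\infty$. If $\chi(\Delta_v)\ne1$ then $H_v^\chi=0$. Otherwise $\dim U_v^\chi=1$.
\item $\dim W_v(\delta)^\chi=\dim W_v(\delta)^{\chi^{-1}}$ for every $v$ and $\chi$.
\end{enumerate}
\end{lem}

\begin{proof}
Under the principal polarization the dual of $\lambda$ is $1-\zeta^{-1}$, a unit multiple of $\lambda$. Thus (i) follows from Tate local duality \cite[\S I.3]{milne}.

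If $v\nmid\ell\infty$ and $\ell\mid v(\delta)$, then $J_\delta$ has good reduction at $v$, so $W_v(\delta)=U_v$. If $\ell\nmid v(\delta)$, some element of the inertia group at $w\mid v$ acts on $J_\delta[\ell^\infty]$ as $\zeta$. The $\ell$-power torsion over the maximal unramified extension of $F'_w$ is therefore $J_\delta[\lambda]$. Hence $J_\delta[\lambda]$ maps onto $J_\delta(F'_w)/\lambda$, and its nonzero elements have ramified Kummer classes. This proves (ii).

For $v\nmid\ell\infty$ the map $F_v^\times/F_v^{\times\ell}\to (F'_w)^\times/(F'_w)^{\times\ell}$ is an injection between groups of order $\ell^2$. So $H_v\cong\F_\ell[\Delta/\Delta_v]^2$ and $U_v\cong\F_\ell[\Delta/\Delta_v]$, which gives (iii).

For (iv) we may assume $v$ is finite. Let $\cJ$ be the pro-$\ell$ completion of $\prod_{w\mid v}J_\delta(F'_w)$. In the Grothendieck group of $\F_\ell[\Delta]$, the class $[\cJ/\lambda\cJ]-[\cJ[\lambda]]$ depends only on $\cJ\otimes\Q$. This space is zero if $v\nmid\ell$. If $v\mid\ell$ it is free over $\Q_\ell(\zeta)[\Delta]$, by the logarithm and the normal basis theorem. Since $\cJ[\lambda]\cong\F_\ell[\Delta/\Delta_v]$, the module $W_v(\delta)\cong\cJ/\lambda\cJ$ is self-dual.
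\end{proof}

\begin{lem}
\label{order}
The dimension of $\Sel(\delta)^\chi$ depends only on $\delta$ and the order of $\chi$.
\end{lem}

\begin{proof}
The dimension is unchanged by $\chi\mapsto\chi^\ell$, so it suffices to compare $\chi\neq1$ with $\chi^{-1}$. Since $\ell\nmid e$, restriction identifies $\Sel(\delta)^\chi$ with a Selmer group over $F$ for the module $\bmu_\ell\otimes k(\chi^{-1})$. By Lemma \ref{local}(i), the dual Selmer group is $\Sel(\delta)^{\chi^{-1}}$. The Greenberg--Wiles formula \cite[Theorem 8.7.9]{nsw} gives
$$
\dim\Sel(\delta)^\chi-\dim\Sel(\delta)^{\chi^{-1}}=\sum_v\bigl(\dim W_v(\delta)^\chi-\dim k(\chi^{-1})^{\Delta_v}\bigr).
$$
Inverting $\chi$ changes the sign of the left side. It fixes the right side by Lemma \ref{local}(iv). Hence both are zero.
\end{proof}

\begin{prop}
\label{kill}
There is a $\delta\in F^\times$ such that $\Sel(\delta)^\chi=0$ for every $\chi\ne1$.
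\end{prop}

\begin{proof}
Start with any $\delta$, and suppose $\chi\ne1$ has maximal order among the characters with $\Sel(\delta)^\chi\neq0$. We will lower the dimension of this eigenspace without changing the eigenspaces of characters of larger order. By Lemma \ref{order}, repeating this proves the proposition.

By Lemma \ref{order} there is a submodule $V\subset\Sel(\delta)$ in which both $\chi$ and $\chi^{-1}$ occur. Choose $V$ minimal, so that it is simple or a sum of two nonisomorphic simple modules. A generator $g$ of $\ker\chi$ acts trivially on $V$. Choose $\phi\in\Hom(V,\bmu_\ell)$ nontrivial on each simple summand. The field $F'(V^{1/\ell})$ is Galois over $F$, and its group $\Hom(V,\bmu_\ell)\rtimes\Delta$ has no quotient of order $\ell$.

Let $\Sigma$ consist of the primes that divide $\ell$, ramify in $F'$, or occur in $\delta$. Let $F_\Sigma$ be the maximal abelian extension of $F$ of exponent $\ell$ unramified outside $\Sigma$. It is linearly disjoint from $F'(V^{1/\ell})$. By the Chebotarev theorem, there is a prime $\p\notin\Sigma$ that splits completely in $F_\Sigma$ and has Frobenius $(\phi,g)$. Since $g$ commutes with $\phi$ and has order prime to $\ell$, localization $V\to U_\p$ is nonzero on each simple summand. By Lemma \ref{local}(iii), the two maps
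\begin{equation}
\label{onto}
\Sel(\delta)^{\chi^{\pm1}}\longrightarrow U_\p^{\chi^{\pm1}}
\end{equation}
are surjective with nonzero target.

Because $\p$ splits in $F_\Sigma$, class field theory provides a $\pi\in F^\times$ that is a local $\ell$-th power at every prime of $\Sigma$, and whose divisor is $\p$ modulo $\ell$-th powers. Then $W_v(\delta\pi)=W_v(\delta)$ for $v\ne\p$, and $W_\p(\delta\pi)\cap U_\p=0$. A character of larger order than $\chi$ is nontrivial on $\Delta_\p=\ker\chi$, so its eigenspace does not change, by Lemma \ref{local}(iii).

Suppose $c\in\Sel(\delta\pi)^\chi$. By Hilbert reciprocity and Lemma \ref{local}(i), $c_\p$ is orthogonal to the image of $\Sel(\delta)^{\chi^{-1}}$. By \eqref{onto} we get $c_\p\in U_\p^\chi$, and so $c_\p=0$. Thus $\Sel(\delta\pi)^\chi$ lies in the kernel of \eqref{onto}, a proper subspace of $\Sel(\delta)^\chi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{stablethm}]
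We use the following case of Kai's theorem (\cite{kai}; see also \cite{zywina}). Let $\Sigma'$ be a finite set of primes of $F$ containing those above $2$. Then every nonempty open subset of $\prod_{v\in\Sigma'}F_v^2$ contains a pair $(a,b)$ of $\Sigma'$-integers such that $a$, $b$ and $a+b$ generate nonzero prime ideals $\p_1,\p_2,\p_3$ of $\cO_{F,\Sigma'}$.

Take $\delta$ as in Proposition \ref{kill}. Let $\Sigma$ consist of the primes that divide $2\ell$, ramify in $F'$, or occur in $\delta$. For $v\in\Sigma$ choose a nonempty open set of pairs $(a,b)\in F_v^2$ on which
$$
ab/(a+b)^2\in\delta F_v^{\times\ell}.
$$
A neighborhood of $(\delta u^\ell,1-\delta u^\ell)$ will do, for small $u\neq 0$. Shrink these sets so that the local Artin symbols of $a$, $b$, $a+b$ in $\Delta$ are constant on them.

Let $\Sigma':=\Sigma\cup\{\fr_1,\fr_2,\fr_3\}$, where the $\fr_i$ are three further primes, inert in $F'$. At $\fr_i$, require the $i$-th of $a,b,a+b$ to have valuation $m_i>0$ and the other two to be units. By Artin reciprocity we can choose the $m_i$ so that the primes $\p_i$ given by Kai's theorem are inert in $F'$.

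Put $x:=a/(a+b)$ and $\delta':=x(1-x)$. Then $W_v(\delta')=W_v(\delta)$, except possibly at the inert primes $\p_i$ and $\fr_i$. By Lemma \ref{local}(iii), $\Sel(\delta')^\chi=0$ for every $\chi\ne1$. So $\Delta$ acts trivially on $J_{\delta'}(F')/\lambda$. By Nakayama's lemma it acts trivially on $J_{\delta'}(F')\otimes\Z_\ell$. Hence $J_{\delta'}$ has the same rank over $F$ and $F'$.

Finally, $(x,1)-\infty\in J_{\delta'}(F)$ corresponds to the point $(x,(\delta')^{1/\ell})-\infty$ of $J_1$, which has degree at most $\ell$ over $F$. Only finitely many torsion points of $J_1$ have such degree. We may choose the open sets to avoid the corresponding values of $x$, and then the rank is positive.
\end{proof}

\section{Approximation by invariant elements}
\label{approx}

We return to the Galois extension $L/\Q$. Let $G_0$ be the set of nontrivial elements of $G$ of prime power order. It generates $G$.

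\begin{prop}
\label{approxprop}
For every $\tau\in G_0$ there is a Diophantine set $\cA_\tau\subset L$, fixed pointwise by $\tau$, whose closure in $\prod_{v\in\Sigma}L_v$ contains $\Z$ for every finite set $\Sigma$ of primes of $L$.
\end{prop}

\begin{proof}
Let $e$ be the order of $\tau$. Choose a prime $\ell\ge5$, unramified in $L$ and prime to $e$, such that $\ell$ and $-1$ generate $(\Z/e\Z)^\times$. Put $F':=L(\bmu_\ell)$ and $F:=L^\tau(\bmu_\ell)$. Then $F'/F$ is cyclic of degree $e$, and $1,\zeta,\dots,\zeta^{\ell-2}$ is a basis of both $F'/L$ and $F/L^\tau$.

Take $A$ from Theorem \ref{stablethm}. Some nonzero integer multiple $\Gamma$ of the group $A(F')$ lies in $A(F)$, and it contains a point $P$ of infinite order. Let $U$ be an affine neighborhood of the origin over $F$, with regular functions $z_1,\dots,z_g$ that are local parameters at the origin. Put $B:=\bigcup_iz_i(\Gamma\cap U)$, and let $\cA$ be the set of all quotients
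$$
\frac{\sum_ic^iz_i(Q')}{\sum_ic^iz_i(Q)},\qquad c\in B,\quad Q,Q'\in\Gamma\cap U,
$$
with nonzero denominator. Then $\cA$ is Diophantine in $F'$ and contained in $F$.

Let $w$ be a prime of $F'$. As $j\to\infty$, the point $j!P$ tends to the origin $w$-adically. For $a\in\Z$ we have
$$
z_i(a\,j!P)/j!\longrightarrow a\,\mu_{i,w},\qquad \mu_{i,w}:=dz_i(\log_wP).
$$
The $\mu_{i,w}$ are not all zero, since $P$ has infinite order. In particular $B$ is infinite. Given finitely many primes $w$, we can therefore choose $c\in B$ with $\sum_ic^i\mu_{i,w}\ne0$ for all of them. With $Q=j!P$ and $Q'=aQ$, the quotient above tends to $a$ at each of these primes.

Let $\cA_\tau$ be the set of coefficients of $1$ in the expansions of elements of $\cA$ in the basis above. It is Diophantine in $L$ and lies in $L^\tau$. Applying the last paragraph to all primes $w$ above $\Sigma$ gives the approximation property.
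\end{proof}

\begin{cor}
\label{graph}
For every $\tau\in G_0$ there is a Diophantine set $\cG_\tau\subset\{(\gamma,\tau\gamma):\gamma\in L\}$ whose closure in $\prod_{v\in\Sigma}L_v^2$ contains $(\alpha,\tau\alpha)$, for every $\alpha\in\cO_L$ and every finite set $\Sigma$ of primes.
\end{cor}

\begin{proof}
Take the pairs $(\sum_i a_i\omega_i,\sum_i a_i\tau(\omega_i))$ with all $a_i\in\cA_\tau$.
\end{proof}

\section{Congruences at primes of odd order}
\label{oddsec}

Here we build a Diophantine test for congruences at all primes of $\odd(x)$ simultaneously, uniformly in $x$. The first lemma is a variant of \cite[Lemma A.3]{bb2}.

\begin{lem}
\label{phi}
There is a Diophantine set $\Phi\subset L$ containing $\cO_L$, no element of which has negative odd valuation at a prime $v\nmid N$.
\end{lem}

\begin{proof}
For $\sigma\in G$ let $Y_\sigma:=\sum_i\sigma(\omega_i)X_i$. For $I\subset G$ and $1\le j\le n$ put
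$$
P_{I,j}:=\sum_{\rho\in G}\rho(\omega_j)\prod_{\sigma\in\rho I}Y_\sigma\in\Z[X_1,\dots,X_n].
$$
Let $\Phi$ be the set of sums $\sum_i u_i\omega_i$, where $u\in L^n$ and all $P_{I,j}(u)$ lie in the set $\Phi_0$ of Theorem \ref{inputs}(ii). Taking $u\in\Z^n$ shows that $\cO_L\subset\Phi$.

Given such a $u\in L^n$ and $v\nmid N$, let $e_1\le\dots\le e_n$ be the valuations of the $Y_\sigma(u)$. One of them is $v(\sum_i u_i\omega_i)$. The matrix $(\rho(\omega_j))$ is invertible over the valuation ring of $v$, so
$$
\min_{|I|=r,\;j}v(P_{I,j}(u))=e_1+\dots+e_r.
$$
If $e_r<0$, this minimum is negative and hence even. By induction on $r$, every negative $e_r$ is even.
\end{proof}

\begin{defn}
For $x,y,y'\in L^\times$, write $y\approx_xy'$ if there are $x_0\in xL^{\times2}$ and $z,z'\in L$ such that
$$
x_0,\ z,\ z',\ x_0z,\ x_0z'\in\Phi\qquad\text{and}\qquad y(1+x_0z')=y'(1+x_0z).
$$
This is a Diophantine condition on $(x,y,y')$.
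\end{defn}

\begin{lem}
\label{test}
\hfill
\begin{enumerate}
\item If $y\approx_xy'$, then $v(y/y'-1)>0$ for every $v\in\odd(x)$.
\item Suppose $x_0\in\cO_L\cap xL^{\times2}$, and $v(y/y'-1)\ge v(x_0)$ for every prime $v\mid x_0$. Then $y\approx_xy'$.
\end{enumerate}
\end{lem}

\begin{proof}
In (i), $v(x_0)$ is odd and therefore positive. If $z\ne0$, one of $v(z)$ and $v(x_0z)$ is odd and therefore positive. In all cases $v(x_0z)>0$. Likewise $v(x_0z')>0$, and (i) follows.

In (ii), write $y/y'=1+x_0u$. The denominator ideal of $u$ is prime to $x_0$, so there is a $z'\in\cO_L$ with $(1+x_0z')u\in\cO_L$. Take $z:=z'+(1+x_0z')u$.
\end{proof}

\section{Rational square classes}
\label{classes}

We now prove a sharper form of Theorem \ref{thmb}, in which the square root is taken in the field generated by the element. This refinement is what allows us to obtain points over $\Q$ in \S\ref{final}.

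\begin{thm}
\label{Qthm}
There is a $G$-stable Diophantine set $\cQ\subset L^\times$ such that
\begin{enumerate}
\item $\cQ$ contains every positive integer congruent to $1$ modulo $N$,
\item every $x\in\cQ$ lies in $\Q^\times\,\Q(x)^{\times2}$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cQ_0$ be the Diophantine set of $x\in L^\times$ satisfying the following conditions.
\begin{itemize}
\item[(a)] $x$ is totally positive, and $v(x-1)\ge v(N)$ for every $v\mid N$.
\item[(b)] For every $\tau\in G_0$ there are nonzero $\xi,\beta\in\cA_\tau$ with $\xi\approx_xx$ and $\beta\approx_\xi x$.
\item[(c)] For every $u\in\{-1\}\cup S$ there are $w\in L^\times$ and $\alpha_\sigma\in L^\times$, for $\sigma\in G$, with
$$
\prod_{\sigma}\alpha_\sigma\approx_xu,\qquad w^2\approx_{\alpha_1}x,
$$
and such that for every $\sigma\in G$ and $\tau\in G_0$, some nonzero $(\gamma,\gamma')\in\cG_\tau$ satisfies $\gamma\approx_x\alpha_\sigma$ and $\gamma'\approx_x\alpha_{\tau\sigma}$.
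\end{itemize}
It suffices to prove (i) and (ii) for $\cQ_0$, since we can then take $\cQ:=\bigcap_\sigma\sigma\cQ_0$. We write $(\;,\;)_v$ for the quadratic Hilbert symbol and $\Nm$ for the norm from $L$ to $\Q$.

\smallskip\noindent{\em Step 1: if $x\in\cQ_0$, then $\odd(x)$ is $G$-stable.}
Let $v\in\odd(x)$ and $\tau\in G_0$, and take $\xi,\beta$ from (b). By Lemma \ref{test}(i), $v(\xi)=v(x)$ is odd. Since $\tau$ fixes $\xi$, both $v$ and $\tau v$ lie in $\odd(\xi)$. Since $\tau$ fixes $\beta$, the same lemma gives
$$
(\tau v)(x)=(\tau v)(\beta)=v(\beta)=v(x).
$$
Thus $\odd(x)$ is the set of primes of $L$ dividing some positive squarefree integer $d$ prime to $N$.

\smallskip\noindent{\em Step 2: $d$ is a square in $\Q_p$ for every $p\in S$.}
Fix $u\in\{-1\}\cup S$, take witnesses from (c), and put $\alpha:=\alpha_1$. The elements $\gamma/\alpha_\sigma$ and $\tau(\gamma)/\alpha_{\tau\sigma}$ are congruent to $1$ at every $v\mid d$. Hence so is $\alpha_{\tau\sigma}/\tau(\alpha_\sigma)$. As $G_0$ generates $G$, so is every $\alpha_\sigma/\sigma(\alpha)$. Therefore $\Nm\alpha\equiv u\pmod q$ for every rational prime $q\mid d$.

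By (a), $x$ is a local square at all $v\mid N\infty$. By (c) and Hensel's lemma, it is a local square at all $v\in\odd(\alpha)$. In particular $\odd(\alpha)$ and $\odd(x)$ are disjoint. It follows that $(\alpha,x)_v=1$ for $v\nmid d$, and that $(\alpha,x)_v=(\alpha,d)_v$ for $v\mid d$. Moreover
\begin{equation}
\label{jacobi}
\prod_{v\mid d}(\alpha,d)_v=\prod_{q\mid d}(\Nm\alpha,d)_q=\Bigl(\frac ud\Bigr).
\end{equation}
By Hilbert reciprocity this Jacobi symbol is $1$. The cases $u=-1$ and $u=2$ give $d\equiv1\pmod8$. Quadratic reciprocity then gives $\bigl(\frac dp\bigr)=1$ for odd $p\in S$.

\smallskip\noindent{\em Step 3: proof of (ii).}
Let $M:=\Q(x)$. Since $L/\Q$ is unramified outside $S$, the element $x/d$ has even valuation at every prime of $M$ not above $S$. By (a) and Step 2, it is a square in every completion of $M$ above $S$. So $M(\sqrt{x/d})/M$ is unramified at all finite primes and split at those above $S$. These generate the narrow class group of $M$, and hence $x/d\in M^{\times2}$.

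\smallskip\noindent{\em Step 4: proof of (i).}
Let $x\equiv1\pmod N$ be a positive integer with squarefree part $d$. Condition (a) is clear. For (b), use Proposition \ref{approxprop} and Lemma \ref{test}(ii) twice, choosing first $\xi$ and then $\beta$ close to $x$ at the finitely many primes required.

Let $u\in\{-1\}\cup S$. Since $d$ is a square in $\Q_p$ for $p\in S$, we have $\bigl(\frac ud\bigr)=1$. The norm $(\cO_L/d)^\times\to(\Z/d)^\times$ is surjective, because the primes dividing $d$ are unramified. By Dirichlet's theorem for ray classes, there is an $\alpha\in\cO_L$ that generates a prime ideal $\fa\nmid Nx$ and has $\Nm\alpha\equiv u\pmod d$. The symbol $(\alpha,x)_v$ is trivial unless $v\mid d\fa$. Hilbert reciprocity and \eqref{jacobi} give $(\alpha,x)_\fa=1$, so $x\equiv w^2\pmod\fa$ for some $w\in\cO_L$. Put $\alpha_\sigma:=\sigma(\alpha)$, and choose the pairs $(\gamma,\gamma')$ by Corollary \ref{graph}. Then (c) follows from Lemma \ref{test}(ii).
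\end{proof}

\begin{proof}[Proof of Theorem \ref{thmb}]
Let $L$ be the Galois closure of $K$. The set $\cQ\cap K$ is Diophantine in $K$, and it lies in $\Q^\times K^{\times2}$ by Theorem \ref{Qthm}(ii). The classes of the positive integers congruent to $1$ modulo $N$ form a subgroup of finite index in $\Q^\times/\Q^{\times2}$. As $c$ runs through coset representatives, the sets $c\,(\cQ\cap K)K^{\times2}$ have union $\Q^\times K^{\times2}$.
\end{proof}

\section{Doubling}
\label{doubling}

In this section we show that if $\Q$ is not Diophantine in $L$, then arbitrarily many elements of $L$ give the same square classes when substituted into a given list of polynomials.

\begin{defn}
Let $\cP$ be the set of polynomials in $1+N\Z[T]$ with nonnegative coefficients. It is stable under $T\mapsto T+a$ for every integer $a\ge0$. For a finite set $\cF\subset\cP$, an \emph{$\cF$-cluster} is a finite set $X\subset L$ such that
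$$
g(t)\in\cQ\quad\text{and}\quad g(t)/g(t')\in L^{\times2}\qquad\text{for all $g\in\cF$ and $t,t'\in X$.}
$$
\end{defn}

\begin{lem}
\label{conj}
If $X$ is an $\cF$-cluster and $\sigma\in G$, then $X\cup\sigma X$ is an $\cF$-cluster.
\end{lem}

\begin{proof}
We have $g(\sigma t)=\sigma(g(t))$, and $\cQ$ is $G$-stable. By Theorem \ref{Qthm}(ii), $\sigma(x)/x$ is a square in $L$ for every $x\in\cQ$.
\end{proof}

\begin{thm}
\label{double}
Suppose $\Q$ is not Diophantine in $L$. Then for every finite $\cF\subset\cP$ there are $\cF$-clusters of arbitrarily large size.
\end{thm}

\begin{proof}
By Theorem \ref{Qthm}(i), $\{0\}$ is a cluster for every $\cF$. Suppose that clusters of size $k$ exist for every $\cF$. We show that the same is true for size $2k$.

Fix $\cF$. Let $Y$ be the set of $a\in L$ for which there are distinct $t_1,\dots,t_k\in L$ such that each of the sets
$$
X_c:=\{ca+t_1,\dots,ca+t_k\},\qquad c=0,1,\dots,k^2,
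$$
is an $\cF$-cluster. Since $\cQ$ is Diophantine, so is $Y$. If $a\geq0$ is an integer, the induction hypothesis applied to
$$
\{g(T+ca):g\in\cF,\ 0\le c\le k^2\}\subset\cP
$$
shows that $a\in Y$.

If $Y$ were contained in $\Q$, then $\Q$ would be the set of quotients $(a_1-a_2)/a_3$ with $a_i\in Y$ and $a_3\ne0$, and so would be Diophantine. Hence there are $a\in Y$ and $\sigma\in G$ with $\sigma a\ne a$. Take witnesses $t_1,\dots,t_k$ for this $a$. Each of the $k^2$ equations
$$
ca+t_i=c\,\sigma a+\sigma t_j
$$
holds for at most one $c$. So for some $c$ the sets $X_c$ and $\sigma X_c$ are disjoint. By Lemma \ref{conj}, their union is an $\cF$-cluster of size $2k$.
\end{proof}

\section{Points of bounded degree on twists}
\label{count}

Let $E/\Q$ be an elliptic curve. After a change of variables it has an equation $y^2=f(x)$, where $f$ is a monic cubic with positive integer coefficients. The twist $E^{(d)}$ is $dy^2=f(x)$. The next theorem bounds the number of algebraic points on a twisted curve in terms of ranks over $\Q$ alone. For rational points, bounds of this kind go back to Silverman \cite{silverman}.

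\begin{thm}
\label{countthm}
For every $n\ge1$ there are constants $m$ and $C$, depending only on $f$ and $n$, with the following property. Let $d_1,\dots,d_m\in\Q^\times$, and put $r:=\sum_j\rk E^{(d_j)}(\Q)$. Then at most $C^{1+r}$ algebraic numbers $t$ of degree at most $n$ satisfy
$$
f(t+j)\in d_j\,\Q(t)^{\times2}\qquad\text{for $1\le j\le m$.}
$$
\end{thm}

For $1\le e\le n$, let $V_e$ be the variety over $\bar\Q$ with coordinates $t_i$ and $y_{ij}$, for $1\le i\le e$ and $1\le j\le m$, defined by
$$
y_{ij}^2=f(t_i+j)\ne0,\qquad t_1,\dots,t_e\ \text{distinct}.
$$
It is \'etale over $\mathbf{A}^e$. Let $\pi:V_e\to E^m$ be the map whose $j$-th component is the sum on $E$ of the points $(t_i+j,y_{ij})$, $1\le i\le e$.

\begin{lem}
\label{nocoset}
If $m$ is sufficiently large in terms of $n$, then $\pi$ maps no irreducible curve in $V_e$ into a translate of an abelian subvariety of dimension at most $n$.
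\end{lem}

\begin{proof}
Suppose $Z$ is such a curve. Work over $\C$, and let $s$ be a local parameter at a general point of $Z$, so that some $t_i'(0)$ is nonzero. The differential $dx/y$ on the $j$-th factor of $E^m$ pulls back to $\phi_j(s)\,ds$, where
$$
\phi_j(s):=\sum_{i=1}^e\frac{t_i'(s)}{y_{ij}(s)}.
$$
By assumption the $\phi_j$ span a space of dimension at most $n$. Hence there are $c_0,\dots,c_n\in\C$, not all zero, such that
\begin{equation}
\label{relation}
\sum_{k=0}^nc_k\phi_j^{(k)}(0)=0\qquad\text{for $1\le j\le m$.}
\end{equation}

Let $b$ be a variable and put $f_i(b):=f(t_i(0)+b)$. By the chain rule,
$$
\sum_{k=0}^nc_k\,\frac{d^k}{ds^k}\biggl(\frac{t_i'(s)}{\sqrt{f(t_i(s)+b)}}\biggr)\bigg|_{s=0}=\frac{q_i(b)}{f_i(b)^n\sqrt{f_i(b)}}
$$
for a polynomial $q_i$ of degree at most $3n$, with the same branch of the square root on both sides. If $t_i'(0)\ne0$, the $k$-th derivative has a pole of order exactly $k+\frac12$ at each root of $f_i$. So $q_i\ne0$ for such $i$.

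The $f_i$ are distinct monic squarefree polynomials, so their square roots are linearly independent over $\C(b)$. Therefore
$$
R(b):=\prod_{\epsilon\in\{\pm1\}^e}\ \sum_{i=1}^e\frac{\epsilon_i\,q_i(b)}{f_i(b)^n\sqrt{f_i(b)}}
$$
is a nonzero rational function, and its degree is bounded in terms of $n$. By \eqref{relation} it vanishes at $b=1,\dots,m$. This bounds $m$.
\end{proof}

Fix $m$ as in Lemma \ref{nocoset}.

\begin{lem}
\label{ml}
There is a constant $C$ such that $|\pi^{-1}(\Gamma)|\le C^{1+r}$ for every finitely generated subgroup $\Gamma\subset E^m(\bar\Q)$ of rank $r$.
\end{lem}

\begin{proof}
By Lemma \ref{nocoset} the fibers of $\pi$ are finite, so they have bounded size. We prove a bound of the stated form for $V\cap\pi^{-1}(\Gamma)$, for every irreducible closed $V\subset V_e$, by induction on $\dim V$. We may assume that $\dim V>0$.

Let $W$ be the closure of $\pi(V)$, so that $\dim W\le n$. Suppose that a nonzero abelian subvariety $B$ stabilizes $W$. Then $\pi(V)$ contains a dense open subset of some translate of $B$. The preimage of that translate contains a curve, contrary to Lemma \ref{nocoset}. So $W$ has finite stabilizer. By the theorem of Ueno and Kawamata \cite{kawamata}, the union $W_1$ of all translates of nonzero abelian subvarieties contained in $W$ is a proper closed subset of $W$.

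R\'emond's theorem \cite{remond} says that $W\cap\Gamma$ is covered by at most $C_W^{1+r}$ translates of abelian subvarieties contained in $W$, with $C_W$ independent of $\Gamma$. Hence at most $C_W^{1+r}$ points of $W\cap\Gamma$ lie outside $W_1$. The induction hypothesis applies to the components of $V\cap\pi^{-1}(W_1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{countthm}]
Embed $E^{(d_j)}(\Q)$ in $E(\bar\Q)$ by $(x,y)\mapsto(x,\sqrt{d_j}\,y)$, and let $\Gamma\subset E^m(\bar\Q)$ be the product of the images. It has rank $r$.

Suppose $t$ has degree $e\le n$, and $f(t+j)=d_jw_j^2$ with $w_j\in\Q(t)^\times$. Let $\sigma_1,\dots,\sigma_e$ be the embeddings of $\Q(t)$ in $\bar\Q$, with $\sigma_1$ the inclusion. Setting $t_i:=\sigma_it$ and $y_{ij}:=\sqrt{d_j}\,\sigma_iw_j$ gives a point of $V_e$ that determines $t$. The $j$-th component of its image under $\pi$ comes from the trace to $\Q$ of the point $(t+j,w_j)\in E^{(d_j)}(\Q(t))$. So the image lies in $\Gamma$. Now apply Lemma \ref{ml} for each $e\le n$.
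\end{proof}

\section{The dichotomy}
\label{final}

\begin{thm}
\label{main}
Suppose $\Q$ is not Diophantine in some number field $K$. Then every elliptic curve $E/\Q$ has quadratic twists of arbitrarily large rank over $\Q$.
\end{thm}

\begin{proof}
Let $L$ be the Galois closure of $K$, and let $n:=[L:\Q]$. By \S\ref{notation}, $\Q$ is not Diophantine in $L$. Take $f$, $m$ and $C$ as in Theorem \ref{countthm}. Put
$$
D:=N\prod_{j=1}^mf(j),\qquad g_j(T):=\frac{f(DT+j)}{f(j)}\in\cP,\qquad\cF:=\{g_1,\dots,g_m\}.
$$
Let $X$ be an $\cF$-cluster. By Theorem \ref{Qthm}(ii), for every $t\in X$ there are $d_j(t)\in\Q^\times$ with
$$
f(Dt+j)\in d_j(t)\,\Q(t)^{\times2}.
$$
The class of $d_j(t)$ in $L^\times/L^{\times2}$ does not depend on $t$. The kernel of $\Q^\times/\Q^{\times2}\to L^\times/L^{\times2}$ has order at most $n$. So at least $|X|/n^m$ elements of $X$ give one and the same tuple $(d_1,\dots,d_m)$ modulo rational squares. Theorem \ref{countthm}, applied to the numbers $Dt$, gives
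$$
|X|\le n^mC^{1+r},\qquad r=\sum_{j=1}^m\rk E^{(d_j)}(\Q).
$$
By Theorem \ref{double}, $|X|$ can be arbitrarily large, while $n$, $m$ and $C$ are fixed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thma}]
If (ii) fails, then Theorem \ref{main} shows that $\Q$ is Diophantine in every number field $K$. By Theorem \ref{inputs}(i), so is $\Z$. An algorithm for solvability over $K$ would then give one over $\Z$, contradicting the theorem of Davis, Putnam, Robinson and Matiyasevich \cite{mat}.
\end{proof}

\begin{rem}
Descent bounds the rank of $E^{(d)}(\Q)$ in terms of the number of primes dividing $d$, and the results of \cite{smith} control it for almost all $d$. Neither contradicts the conclusion of Theorem \ref{main}, because our construction gives no control over the size or the prime factors of the $d_j$. This is the obstacle to proving Theorem \ref{thma}(i) unconditionally by our method.
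\end{rem}

\end{document}
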